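\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\con}{\mathbin{\lrcorner}}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Higher Lifting Does Not Help: The Sharp Threshold of the Sum-of-Squares Hierarchy for Gaussian Phase Retrieval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Convex relaxations of phase retrieval differ in how far they lift the unknown vector. PhaseMax does not lift it, PhaseLift lifts it to a matrix, and the sum-of-squares hierarchy lifts it to tensors of any order. We prove that, for real Gaussian measurements, lifting beyond matrices does not lower the oversampling ratio at which the relaxation becomes exact. All degrees from $2$ to $c\log n/\log\log n$ have the same sharp threshold $m=\delta_*n$. The constant $\delta_*$ is given by a scalar variational formula and lies between $3.2$ and $3.5$. The main tool is a deterministic extension theorem: an incoherent solution of a degree-two relaxation with binary variables extends to high degree with exactly the same mean and covariance, even when the covariance is singular.
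\end{abstract}

\section{Introduction}
In real phase retrieval, one seeks $x_0\in\R^n$, up to sign, given the magnitudes $y_i=|\ip{a_i}{x_0}|$, $i=1\ldots m$. We take the $a_i$ to be independent standard Gaussian vectors. The semidefinite program PhaseLift \cite{CSV} recovers $x_0x_0^\intercal$ from $O(n)$ measurements. In fact, its feasible set is then a single point, so no objective is needed \cite{CL,DH}. The linear program PhaseMax \cite{BR,GS} achieves the same order without lifting, given an anchor vector correlated with $x_0$. Hand and Voroninski \cite{HV} gave an elementary proof of this, and its exact threshold was found in \cite{DTL}. A threshold of $3n$ for PhaseLift with a trace objective is stated in \cite{ASH}; we do not use that statement.

These results leave open how much can be gained by lifting. PhaseLift is the first level of the sum-of-squares hierarchy \cite{Las,Par}. A sufficiently high level is exact as soon as the equations determine $\pm x_0$, which happens almost surely at $m=n+1$. One might therefore expect each further level to save a fraction of the measurements.

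The closest earlier lower bounds concern the Sherrington--Kirkpatrick model. Kunisky and Bandeira \cite{KB} and Mohanty, Raghavendra and Xu \cite{MRX} passed from degree two to degree four, after perturbing the second moments. Kunisky \cite{Kun} introduced multiharmonic polynomials into this subject. He obtained extensions of high degree for incoherent matrices of high rank, and of degree six for that model. Ghosh, Jeronimo, Jones, Potechin and Rajendran \cite{GJJPR} showed that degree $n^{\Omega(1)}$ cannot refute the random system $\ip{a_i}{x}^2=1$ when $m\le n^{3/2-\eps}$. Phase retrieval differs from that system because the magnitudes are unequal and come from a true solution, and its transition occurs at linear $m$.

In this paper, we show that no level of polynomial size improves on the threshold of the first level. As in \cite{HV}, we treat real signals. The proof constructs an incoherent spurious solution of PhaseLift at every ratio below its threshold, and extends that solution to high degree. We take from \cite{Kun} the idea of testing positivity on multiharmonic polynomials. The new step is to solve for the higher cumulants exactly and to estimate them by induction, which avoids expansions into graph matrices.

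\section{Main Result}
Let $D$ be even. A \emph{pseudoexpectation of degree $D$} for quadratic equations $g_i(x)=0$ is a linear functional $\pE$ on polynomials of degree at most $D$ such that
\[
\pE 1=1,\qquad \pE P^2\ge0\quad(\deg P\le D/2),\qquad \pE[Pg_i]=0\quad(\deg P\le D-2).
\]
Let $\X_D$ be the set of matrices $\pE xx^\intercal$ obtained from the equations $\ip{a_i}{x}^2=y_i^2$. It is described by a semidefinite program of size $n^{O(D)}$, and
\[
\{X\succeq0:\ a_i^\intercal Xa_i=y_i^2,\ i=1\ldots m\}=\X_2\supseteq\X_4\supseteq\cdots\ni x_0x_0^\intercal .
\]
To define the threshold, let $y$ and $\xi$ be independent scalars, distributed as $|\mathcal N(0,1)|$ and $\mathcal N(0,1)$. Set
\begin{equation}\label{threshold}
1-\frac1{\delta_*}=\sup_{w}\ \min\left\{\frac{(\E\sqrt{yw})^2}{\E yw},\ \frac{(\E\xi w)^2}{\E w^2-(\E yw)^2}\right\},
\end{equation}
where $w=w(y,\xi)\ge0$ ranges over square integrable functions that are not multiples of $y$.

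\begin{theorem}\label{main}
Fix a nonzero $x_0\in\R^n$. Let $a_i$ be i.i.d.\ $\mathcal N(0,I_{n\times n})$, and let $m/n\to\delta$. The following hold with probability tending to one.
\begin{enumerate}
\item[(a)] If $\delta<\delta_*$, then for every even $D\le c\log n/\log\log n$ the set $\X_D$ contains a matrix $X$ with $\|X-x_0x_0^\intercal\|\ge\gamma\|x_0\|^2$.
\item[(b)] If $\delta>\delta_*$, then $\X_D=\{x_0x_0^\intercal\}$ for every even $D\ge2$.
\end{enumerate}
Here $c>0$ is universal, $\gamma>0$ depends only on $\delta$, and $3.2<\delta_*<3.5$.
\end{theorem}

The main content is part (a). Part (b) concerns only degree two, and it shows that (a) is sharp. The theorem describes when the relaxed constraints determine the signal, and it does not rule out recovery by other means. In particular, an objective can select $x_0$ from a larger feasible set. PhaseMax succeeds for every $\delta>3$ if its anchor is independent of the $a_i$ and within $30^\circ$ of $x_0$ \cite{GS}. Thus a linear program with such an anchor succeeds at ratios where no polynomial-size level of the hierarchy is exact.

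Part (a) rests on the following deterministic result, in which $\circ$ is the entrywise product.

\begin{theorem}\label{extension}
There is a universal $c_0$ with the following property. Let $K\ge2$, let $D\ge2$ be even, and let $m\ge(KD)^{c_0D}$. Let $v_1,\ldots,v_m\in\R^r$ be unit vectors whose Gram matrix $C$ satisfies
\[
\|C\|\le K,\qquad C\circ C\succeq I/K,\qquad |C_{ij}|\le K/\sqrt m\quad(i\ne j),
\]
and let $|\beta_i|\le K$. Then the equations $\ip{v_i}{z}^2=1+\beta_i\ip{v_i}{z}$ have a pseudoexpectation of degree $D$ with $\pE z=0$ and $\pE zz^\intercal=I$.
\end{theorem}

Since the first two moments are preserved, so is the value of every quadratic objective. For example, take $\beta_i=0$. Then the Gram matrix of any real equiangular tight frame of bounded redundancy extends to a pseudoexpectation on $\{\pm1\}^m$ of degree $\Omega(\log m/\log\log m)$. Degree four was treated in \cite{BK}.

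\section{Proof}
Unmarked norms are Euclidean for vectors and spectral for matrices. ``With high probability'' means with probability tending to one. In the proof of Theorem \ref{main}, implicit constants may depend on $\delta$. That proof uses Theorem \ref{extension}, a lemma describing a random subspace given the minimizer of a convex function on it (Lemma \ref{planting}), and a lemma producing a covariance with prescribed diagonal (Lemma \ref{diagonal}).

We also use two forms of Gordon's comparison inequality \cite{Gor}. Let $G\in\R^{k\times l}$, $g\in\R^k$ and $h\in\R^l$ be independent and standard Gaussian. For closed sets $\mathcal S\subset\R^k$ and $\mathcal S'\subset S^{k-1}$,
\begin{align}
\PP(Gw\in\mathcal S\text{ for some unit }w)&\le2\,\PP\bigl(\dist(g,\mathcal S)\le\|h\|\bigr),\label{G1}\\
\PP(G^\intercal u=0\text{ for some }u\in\mathcal S')&\le2\,\PP\Bigl(\max_{u\in\mathcal S'}\ip gu\ge\|h\|\Bigr).\label{G2}
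\end{align}
By scaling, rotation and sign changes, we may take $x_0=e_1$ and $a_i=(y_i,b_i)$, where the $b_i\in\R^{n-1}$ are standard Gaussian and independent of the $y_i$. Let $A=[\,y\ \ B\,]$ have rows $a_i^\intercal$, and put $\eta=1/\delta$. The numerical bounds on $\delta_*$ are Lemma \ref{numbers}.

\begin{proof}[Proof of Theorem \ref{main}(a)]
Adding measurements shrinks $\X_D$, so we may assume $\delta>2$. Choose $\eta_0<\eta$ and a function $w_*$ for which both ratios in \eqref{threshold} exceed $1-\eta_0$. We may assume $\E yw_*=1$ and $\E\xi w_*>0$. The second ratio is then the squared cosine of the angle between $w_*-y$ and $\xi$ in $L^2$.

First, we set aside the extreme measurements, which will keep their true signs. For a large constant $L$, let $J=\{i:1/L\le y_i\le L\}$ and $M=|J|$. Let $h_0$ be the least-norm solution of $y_{J^c}+B_{J^c}h_0=0$, and put $\hat y=y_J+B_Jh_0$. With high probability $\|h_0\|\le2\|y_{J^c}\|/\sqrt n$. Hence $\|\hat y-y_J\|/\sqrt M$ is as small as we like when $L$ is large, and $\|\hat y\|_\infty=O(\sqrt{\log M})$.

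Let $G$ be the restriction of $B_J$ to $\ker B_{J^c}$, written in an orthonormal basis. Since $h_0\perp\ker B_{J^c}$, conditionally on $(y,\hat y)$ this is an $M\times N$ standard Gaussian matrix. For large $L$, the ratio $N/M$ converges in probability to a number $\eta_1\in(\eta_0,1)$.

Second, we choose the mean. The set
\[
\mathcal K=\Bigl\{w\in(2/L,2L)^J:\ \Phi(w):=\Bigl(\sum_i\sqrt{y_iw_i}\Bigr)^2-(1-\eta_0)M\sum_iy_iw_i>0\Bigr\}
\]
is open and convex, because $\Phi$ is concave. Let $g\in\R^J$ be an independent standard Gaussian vector, and let $w'_i$ be $w_*(y_i,g_i)$ clipped to $[3/L,L]$. For large $L$, the law of large numbers gives, with high probability,
\[
w'\in\mathcal K,\qquad \dist\bigl(g,\R_+(w'-\hat y)\bigr)^2\le\eta_0M .
\]
Thus $\ip gu\le\sqrt{\eta_0M}$ for every unit $u$ in the polar cone of $\mathcal K-\hat y$. By \eqref{G2}, with high probability no such $u$ lies in $\ker G^\intercal$. By separation, $\range G$ meets $\mathcal K-\hat y$.

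Let $v$ minimize, over $\range G$, the barrier
\[
f(v)=-\log\Phi(w)-\sum_i\log\bigl((w_i-2/L)(2L-w_i)\bigr),\qquad w=\hat y+v\in\mathcal K,
\]
and let $\nu$ and $\xi$ be as in Lemma \ref{planting}. A positive fraction of the indices satisfy $\hat y_i\le y_i\le3/(2L)$. So $\|v\|=\Omega(\sqrt M)$, while $\|v\|_\infty=O(\sqrt{\log M})$. Lemma \ref{planting}(i) gives $\|\xi\|_\infty=O(\sqrt{\log M})$ with high probability. By the definition of $\xi$,
\begin{equation}\label{flat}
\|\nu\|_\infty=O(\eps),\qquad \eps:=\sqrt{(\log M)/M}.
\end{equation}

Third, we choose the covariance. Put
\[
q_i=y_i^2-(y_i-\tau w_i)^2=2\tau y_iw_i\Bigl(1-\frac{\tau w_i}{2y_i}\Bigr),\qquad q_i'=q_i-\tau'N/M .
\]
Take the constant $\tau\in(0,1)$ small, and then $\tau'>0$ smaller. Since $w\in\mathcal K$ and $\eta_0<\eta_1$, the vector $q'$ satisfies the hypotheses of Lemma \ref{diagonal} with $r=N-1$.

Fix any $v$ satisfying \eqref{flat}, let $P=I-\nu\nu^\intercal$, and let $G'$ be an independent $M\times(N-1)$ Gaussian matrix. With probability $1-O(M^{-10})$, Lemma \ref{diagonal} yields $\Sigma_1=PG'WG'^\intercal P\succeq0$ of norm $O(1)$, equal to $\diag(q')$ up to $O(\eps)$ in every entry. By Lemma \ref{planting}(ii), with high probability such a $\Sigma_1$ also exists for the actual minimizer $v$, with range inside $\range G$.

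Let $\Pi$ be the orthogonal projection onto $\range G$, and set $\Sigma_0=\Sigma_1+\tau'\Pi$. By Lemma \ref{projection} and the Schur product theorem, $\Sigma_0=\diag(q)+O(\eps)$ entrywise, and $\Sigma_0\circ\Sigma_0$ has bounded inverse. Define $\rho\in\R^J$ by
\[
\sum_j(\Sigma_0)_{ij}^2\,\rho_j=q_i-(\Sigma_0)_{ii}\qquad(i\in J).
\]
Then $\|\rho\|=O(\sqrt{\log M})$. Since $\sum_{j\ne i}(\Sigma_0)_{ij}^4=O(\eps^2)$, the $i$th equation gives $|\rho_i|=O(\eps\sqrt{\log M})$. The matrix
\[
\Sigma=\Sigma_0+\Sigma_0\diag(\rho)\Sigma_0
\]
therefore satisfies $\Sigma_0/2\preceq\Sigma\preceq2\Sigma_0$. Its diagonal is exactly $q$, and its other entries are $O(M^{-1/2}\log M)$.

Finally, we extend to high degree. Since $v\in\range G$, there is $e\in\R^n$ with first coordinate $1$ such that $A_Je=w$ and $A_{J^c}e=0$. Since $\range\Sigma\subset\range G$, there is a linear map $T:\R^J\to x_0^\perp$ with $A_JT=\Sigma^{1/2}$ and $A_{J^c}T=0$. Let $v_i$ be the $i$th row of $\Sigma^{1/2}$ divided by $\sqrt{q_i}$, and substitute
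\[
x=x_0-\tau e+Tz .
\]
For $i\notin J$ we have $\ip{a_i}x=y_i$ identically. For $i\in J$,
\[
\ip{a_i}x^2-y_i^2=q_i\bigl(\ip{v_i}z^2-\beta_i\ip{v_i}z-1\bigr),\qquad \beta_i=-2(y_i-\tau w_i)/\sqrt{q_i}.
\]
Theorem \ref{extension} applies to these $M$ vectors with $K=\log^2n$ and any even $D\le c\log n/\log\log n$. It gives $X\in\X_D$ with $x_0^\intercal Xx_0=(1-\tau)^2$, so $\|X-x_0x_0^\intercal\|\ge\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
We construct a dual certificate. For $v\in y^\perp\subset\R^m$, let
\[
f(v)=\min_\alpha\sum_i(s_i-1)^2,\qquad s_i=\sqrt{\alpha y_i^2+2y_iv_i},
\]
where $\alpha$ ranges over the values that make all radicands nonnegative. The square root has infinite slope at zero, so all $s_i>0$ at the minimizing $\alpha$. It follows that $f$ is smooth, with positive definite Hessian and compact sublevel sets. Put $\lambda_i=1/s_i-1$ and $u_i=\lambda_iy_i$. Then $u\perp y$ and $\nabla f=-2u$.

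Let $G$ be $B$ followed by the projection onto $y^\perp$, and let $v$ minimize $f$ on $\range G$. Then $Y=A^\intercal\diag(\lambda)A$ satisfies $Yx_0=A^\intercal u=0$. Write $Q(\omega)=\sum_i\lambda_i\omega_i^2$. Adding a multiple of $y$ to $\omega\in u^\perp$ does not change $Q(\omega)$. Hence, if $Q$ is positive definite on $\range G$, then $Y\succeq0$ has kernel $\R x_0$. Every $X\in\X_2$ satisfies $\ip YX=x_0^\intercal Yx_0=0$, and must then equal $x_0x_0^\intercal$.

We apply Lemma \ref{planting} in $y^\perp$, with $M=m-1$ and $N=n-1$. In its notation,
\[
v=\sigma\xi+\kappa u,\qquad \sigma=\|v\|/\sqrt{M-N},\qquad \kappa=\sigma\sqrt N/\|u\| .
\]
If $\xi$ were uniform on its sphere, each empirical moment of the pairs $(y_i,\xi_i)$ would miss its limit by a fixed amount with probability $O(1/m)$. By Lemma \ref{planting}(i), this probability is $O(m^{-1/2})$ for the actual $\xi$. A diagonal argument gives deterministic sets of \emph{typical} pairs $(y,\xi)$, which have high probability and along which all empirical moments converge.

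Fix $(y,v)$ with $u\perp v$ and $(y,\xi)$ typical. Let $P$ project onto $u^\perp$, and let $G'$ be an independent $m\times(N-1)$ Gaussian matrix. By Lemma \ref{planting}(ii), it suffices to show that
\begin{equation}\label{goal}
Q(\beta v/\sigma+PG'w)>0\quad\text{for all }(\beta,w)\ne0,
\end{equation}
except with probability $o(m^{-4})$, uniformly in $(y,v)$. To prove uniformity, we may consider an arbitrary sequence of such pairs and pass to a subsequence. By Lemma \ref{limit}, we may thus assume that $(\alpha,\sigma,\kappa)$ and all empirical moments converge to those of a scalar solution of \eqref{system}.

For the scalar function $\alpha y+2v\ge0$, the two ratios in \eqref{threshold} equal $\alpha$ and $1-\eta$. Since $1-\eta>1-1/\delta_*$, we get $\alpha+\eta<1$. Take $\mu$ from Lemma \ref{scalar}, and define the vectors $p=v/\sigma$ and $r=\xi-\mu u$. They differ by a multiple of $u$, and
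\begin{equation}\label{margin}
\|p\|^2-\sum_is_ir_i^2\ge(1-\eta-\alpha-o(1))\,m .
\end{equation}
If $\omega\perp u$ and $\zeta-\zeta'\in\R u$, then completing squares gives
\begin{equation}\label{square}
\|\zeta-\omega\|^2+Q(\omega)=\|\zeta\|^2-2\ip{\zeta'}\omega+\sum_i\omega_i^2/s_i\ge\|\zeta\|^2-\sum_is_i\zeta_i'^2 .
\end{equation}
Taking $\omega=\zeta=p$ and $\zeta'=r$ shows $Q(p)>0$, which is \eqref{goal} for $w=0$.

Now suppose that $e\in\R^m$ satisfies $Q(\beta p+Pe)\le0$ for some $\beta$. For a standard Gaussian $g$, apply \eqref{square} with $\omega=\beta p+Pe$, $\zeta=\beta p+Pg$ and $\zeta'=\beta r+g$:
\[
\|g-e\|^2\ge\Bigl(\|Pg\|^2-\sum_is_ig_i^2\Bigr)+2\beta\ip g{p-s\circ r}+\beta^2\Bigl(\|p\|^2-\sum_is_ir_i^2\Bigr).
\]
All empirical moments of $s,p,r$ are bounded. So for fixed $\eps>0$, except with probability $O(m^{-10})$, the first bracket is at least $(1-\alpha-\eps)m$ and $|\ip g{p-s\circ r}|\le\eps m$. For small $\eps$, \eqref{margin} then gives $\|g-e\|^2\ge(\eta+\eps)m$ for all such $e$. Applying \eqref{G1} to the closure of the set of these $e$ proves \eqref{goal} for unit $w$, and hence for all $w\neq0$.
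\end{proof}

We next fix notation for Theorem \ref{extension} and Lemmas \ref{laplacian} and \ref{cumulants}. Let $\eps=K/\sqrt m$. The symbol $\lesssim$ hides a factor $(KD)^{O(1)}$ with a universal exponent. We identify a homogeneous polynomial on $\R^r$ with its symmetric coefficient tensor and use the Frobenius norm, so that $\|PQ\|\le\|P\|\|Q\|$. All degrees are at most $D$. Let $\ell_i(t)=\ip{v_i}t$ and $\partial_i=\ip{v_i}\nabla$. If $\deg P=k$, then $\ip P{\ell_iQ}=k^{-1}\ip{\partial_iP}Q$. Since $\|C\|\le K$,
\begin{equation}\label{frame}
\sum_i\|\partial_iP\|^2\lesssim\|P\|^2,\qquad \Bigl\|\sum_i\ell_iP_i\Bigr\|^2\lesssim\sum_i\|P_i\|^2,\qquad \sum_jC_{ij}^2\lesssim1 .
\end{equation}

Let $H$ be the space of \emph{multiharmonic} polynomials, those with $\partial_j^2S=0$ for all $j$. Let $H^i=\{S\in H:\partial_iS=0\}$. Note that $\partial_iH\subset H^i$. For homogeneous $P$, define
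\[
[P]=\sup\bigl\{|\ip P{ST}|:\ S,T\in H\text{ homogeneous},\ \|S\|=\|T\|=1\bigr\},
\]
and define $[P]_i$ in the same way using $H^i$. These seminorms are at most $\|P\|$, and
\begin{equation}\label{submult}
[PQ]\le[P][Q],\qquad [PQ]_i\le[P]_i[Q]_i .
\end{equation}
Indeed, however the slots of $S\in H$ are split into two groups, $S$ lies in $H\otimes H$, and likewise for $H^i$. The number $\ip{PQ}{ST}$ is an average over ways of matching the slots of $P\otimes Q$ with those of $S\otimes T$. Each term is the value at $(S,T)$ of a tensor product of two bilinear forms, whose norms are at most $[P]$ and $[Q]$.

\begin{proof}[Proof of Theorem \ref{extension}]
Let $F=F_2+\cdots+F_D$ be given by Lemma \ref{cumulants}, and define
\[
\pE P=\bigl(P(\nabla)e^F\bigr)(0).
\]
Since $F_2=\|t\|^2/2$, we have $\pE1=1$, $\pE z=0$ and $\pE zz^\intercal=I$. Put $g_i=\ell_i^2-\beta_i\ell_i-1$. By \eqref{pde}, $g_i(\nabla)e^F$ has no terms of degree at most $D-2$. So $\pE[Pg_i]=0$ whenever $\deg P\le D-2$.

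It remains to prove positivity. For homogeneous $S$, let $\wick S$ be the Hermite polynomial $S(\nabla_t)e^{\ip tz-\|t\|^2/2}|_{t=0}$, whose leading part is $S(z)$. In each degree, the orthogonal complement of $H$ consists of the sums $\sum_i\ell_i^2P_i$. By induction on the degree, every $P$ of degree at most $D/2$ can therefore be written as
\[
P=\sum_{k\le D/2}\wick{S_k}+\sum_ig_iP_i,
\]
with $S_k\in H$ homogeneous of degree $k$ and $\deg P_i\le D/2-2$. Thus $\pE P^2=\pE(\sum_k\wick{S_k})^2$.

Let $Z=e^{F-F_2}$ have homogeneous parts $Z_p$. By Lemma \ref{cumulants} and \eqref{submult}, $[Z_p]\le\eps(2\Lambda)^p$ for $1\le p\le D$. For $S,T\in H$ of degrees $j,k\le D/2$,
\begin{align*}
\pE[\wick S\,\wick T]&=S(\nabla_t)T(\nabla_{t'})\bigl[e^{\ip t{t'}}Z(t+t')\bigr]_{t=t'=0}\\
&=\sum_{l\le\min(j,k)}\frac{j!\,k!}{l!}\binom{j+k-2l}{j-l}\ip{Z_{j+k-2l}}{S\otimes_lT},
\end{align*}
where $\otimes_l$ contracts $l$ slots of $S$ with $l$ slots of $T$. The term $j=k=l$ equals $k!\ip ST$. In every other term, the inner product is at most $[Z_{j+k-2l}]\|S\|\|T\|$ in absolute value, by Cauchy--Schwarz and because slices of multiharmonic tensors are multiharmonic. Hence
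\[
\pE P^2\ge\bigl(1-\eps(KD)^{O(D)}\bigr)\sum_k\|S_k\|^2\ge0
\]
when $c_0$ is large enough.
\end{proof}

We turn to the technical lemmas. The first concerns the Laplacian of the Koszul complex of the operators $\partial_i^2$. Let $\mathcal L=\sum_j\ell_j^2\partial_j^2$. For a tuple $f=(f_1,\ldots,f_m)$ of homogeneous polynomials of equal degree, define $(\Delta f)_i=\Delta_if_i+(\Delta'f)_i$, where
\[
\Delta_i=\mathcal L+4\ell_i\partial_i+2,\qquad (\Delta'f)_i=\sum_{j\ne i}\bigl(4C_{ij}\ell_j\partial_i+2C_{ij}^2\bigr)f_j .
\]
The operators $\mathcal L$ and $\ell_i\partial_i$ are positive semidefinite, so $\Delta_i\succeq2$.

\begin{lemma}\label{laplacian}
Under the hypotheses of Theorem \ref{extension}, $\Delta\succeq1/K$. If $\partial_j^2R_i=\partial_i^2R_j$ for all $i,j$ and $f=\Delta^{-1}R$, then $\partial_i^2\sum_j\ell_j^2f_j=R_i$ for all $i$. Moreover, for homogeneous $P$,
\begin{equation}\label{gap}
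\dist(P,H)^2\lesssim\sum_k\|\partial_k^2P\|^2 .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{frame},
\[
\Bigl|\sum_{i\ne j}C_{ij}\ip{f_i}{\ell_j\partial_if_j}\Bigr|\le\eps\sum_{i,j}\|\partial_jf_i\|\|\partial_if_j\|\lesssim\eps\|f\|^2 .
\]
The remaining terms of $\ip f{\Delta f}$ sum to at least $2\sum_{i,j}C_{ij}^2\ip{f_i}{f_j}\ge(2/K)\|f\|^2$. This proves the first claim.

Let $(d_0P)_i=\partial_i^2P$ and $(d_1f)_{ij}=\partial_i^2f_j-\partial_j^2f_i$ for $i<j$, so that $d_1d_0=0$. To form adjoints, multiply the inner product in degree $k$ by $k!$, which makes $\ell_i$ adjoint to $\partial_i$. The identity $\partial_i^2\ell_j^2-\ell_j^2\partial_i^2=4C_{ij}\ell_j\partial_i+2C_{ij}^2$ gives $\Delta=d_0d_0^*+d_1^*d_1$. If $d_1R=0$ and $\Delta f=R$, then $d_1d_1^*d_1f=0$. Hence $d_1f=0$ and $R=d_0d_0^*f$, which is the second claim. Finally, $\Delta=d_0d_0^*$ on the range of $d_0$. So the nonzero singular values of $d_0$ are at least $K^{-1/2}$, which gives \eqref{gap}.
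\end{proof}

\begin{lemma}\label{cumulants}
Under the hypotheses of Theorem \ref{extension}, there are $\Lambda=(KD)^{O(1)}$ and homogeneous polynomials $F_p$ of degree $p$, with $F_2=\|t\|^2/2$, such that $[F_p]\le\eps\Lambda^{p-2}$ for $3\le p\le D$. Moreover, for every $i$, the sum $F=F_2+\cdots+F_D$ satisfies
\begin{equation}\label{pde}
\partial_i^2F+(\partial_iF)^2-\beta_i\partial_iF-1=0\quad\text{in all degrees at most }D-2 .
\end{equation}
\end{lemma}
\begin{proof}
Equation \eqref{pde} holds in degree zero. In degree $p-2\ge1$ it reads
\[
\partial_i^2F_p=R_i:=\beta_i\partial_iF_{p-1}-\sum_{a+b=p,\ a,b\ge2}\partial_iF_a\,\partial_iF_b .
\]
Suppose it holds in all lower degrees, and let $U=\exp(F_2+\cdots+F_{p-1})$. Then $(\partial_i^2-\beta_i\partial_i-1)U$ equals $-R_i$ plus terms of higher degree. These differential operators commute, and comparing terms of degree $p-4$ gives $\partial_j^2R_i=\partial_i^2R_j$. By Lemma \ref{laplacian}, we may take
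\[
F_p=\sum_i\ell_i^2f_i,\qquad f=\Delta^{-1}R .
\]

Define the contraction $P\con S$ by $\ip{P\con S}T=\ip P{ST}$. We prove three bounds together by induction on $p$:
\begin{align}
\|F_p\con S\|&\le\Lambda^{p-2}\|S\|&&\text{for homogeneous }S\in H\text{ with }1\le\deg S\le p-1,\label{I1}\\
\|\partial_i\partial_jF_p\|&\le\eps\Lambda^{p-2}&&\text{for }i\ne j,\label{I2}\\
[F_p]&\le\eps\Lambda^{p-2}&&\text{if }p\ge3.\label{I3}
\end{align}
They hold for $p=2$. Let $p\ge3$, assume them in lower degrees, and put $W=\Lambda^{p-3}$. The implicit factors below do not depend on $\Lambda$ or $p$.

\emph{Step 1: bounds on $R$.} For $w\in\R^m$, $i\ne j$, and homogeneous $S\in H$ of positive degree, we claim that
\begin{gather}
\Bigl\|\sum_kw_kR_k\Bigr\|\lesssim W\|w\|,\qquad \|\partial_jR_i\|\lesssim\eps W,\qquad [R_i]_i\lesssim\eps W,\label{Ra}\\
\sum_k\|R_k\con S\|^2\lesssim W^2\|S\|^2,\qquad \sum_k\|\partial_i\partial_jR_k\|^2\lesssim\eps^2W^2.\label{Rb}
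\end{gather}
Linear forms lie in $H$. So by \eqref{I1}, for $a<p$ the map $w\mapsto\sum_kw_k\partial_kF_a$ has norm $\lesssim\Lambda^{a-2}$. This handles the linear term in the first bound of \eqref{Ra}. For a product term, apply this map to the first factor of $\sum_ke_k\otimes w_k\partial_kF_b$. The second bound follows from the product rule and \eqref{I2}.

For the third bound, by \eqref{submult} it suffices to show $[\partial_iF_a]_i\lesssim\eps\Lambda^{a-2}$ for $a<p$. For $a=2$ we have $[\ell_i]_i=0$. For $a\ge3$, take unit $S,T\in H^i$ with degrees summing to $a-1$, where we may assume $\deg S\ge1$. We have $\partial_k^2(\ell_iT)=2C_{ik}\partial_kT$, which vanishes for $k=i$. So \eqref{gap} gives $\dist(\ell_iT,H)\lesssim\eps$. In the identity
\[
\ip{\partial_iF_a}{ST}=a\ip{F_a\con S}{\ell_iT},
\]
use \eqref{I3} for the component of $\ell_iT$ in $H$, and \eqref{I1} for the remainder.

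In \eqref{Rb}, the linear term of $R_k$ is controlled by \eqref{frame}, \eqref{I1} and \eqref{I2}. The polynomial $(\partial_kF_a\,\partial_kF_b)\con S$ is an average of symmetrizations of tensors $(\Gamma_k\otimes\Gamma_k')S$. Here $S$ is viewed in $H\otimes H$, and $\Gamma_k$ and $\Gamma_k'$ contract its two groups of slots into $\partial_kF_a$ and $\partial_kF_b$. One group, say the first, is nonempty. By \eqref{I1} and \eqref{frame}, the stacked map $(\Gamma_k)_k$ has norm $\lesssim\Lambda^{a-2}$, and each $\Gamma_k'$ has norm $\lesssim\Lambda^{b-2}$. This gives the first bound of \eqref{Rb}.

For the second, expand by the product rule. Terms with $\partial_i\partial_j$ on one factor are controlled by \eqref{I2} and \eqref{frame}. In a mixed term $\partial_i\partial_kF_a\cdot\partial_j\partial_kF_b$ with $k\ne j$, apply \eqref{I2} to the second factor and sum the squares of the first using \eqref{frame}. For $k=j$, apply \eqref{I2} to the first factor.

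\emph{Step 2: the block diagonal solution.} Let $h_i=\Delta_i^{-1}R_i$, so that $\|h_i\|\lesssim W$. We show that $h$ also satisfies the three bounds \eqref{Ra}. The first follows from \eqref{frame} and
\[
(\mathcal L+2)\sum_kw_kh_k=\sum_kw_kR_k-4\sum_k\ell_k\,w_k\partial_kh_k .
\]
For the second, apply $\partial_j$ to $\Delta_ih_i=R_i$:
\[
(\Delta_i+2\ell_j\partial_j)\,\partial_jh_i=\partial_jR_i-4C_{ij}\partial_ih_i-2\sum_{k\ne j}C_{jk}\ell_k\partial_k^2h_i .
\]
The right side has norm $\lesssim\eps W$, and the operator on the left is at least $2$. For the third, pair $2h_i=R_i-4\ell_i\partial_ih_i-\mathcal Lh_i$ with $ST$, where $S,T\in H^i$ have unit norm. We have $\partial_i(ST)=0$ and $\partial_j^2(ST)=2\partial_jS\,\partial_jT$. Hence
\[
|\ip{h_i}{ST}|\lesssim[R_i]_i+\sum_{j\ne i}\|\partial_j^2h_i\|\|\partial_jS\|\|\partial_jT\|\lesssim\eps W .
\]

\emph{Step 3: the correction.} By Step 2 and \eqref{frame},
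\[
\|(\Delta'h)_i\|\lesssim\Bigl(\sum_{j\ne i}C_{ij}^2\|\partial_ih_j\|^2\Bigr)^{1/2}+W\Bigl(\sum_{j\ne i}C_{ij}^4\Bigr)^{1/2}\lesssim\eps W .
\]
The difference $g=f-h$ solves $\Delta g=-\Delta'h$, so $\|g\|\lesssim\sqrt m\,\eps W\lesssim W$. By \eqref{frame} and Cauchy--Schwarz, $\|(\Delta'g)_i\|\lesssim\eps\|g\|$. The equation $\Delta_ig_i=-(\Delta'h)_i-(\Delta'g)_i$ now gives $\|g_i\|\lesssim\eps W$. Thus $[f_i]_i\lesssim\eps W$.

\emph{Step 4: closing the induction.} For homogeneous unit $S,T\in H$, we have $\partial_iS,\partial_iT\in H^i$. So
\[
|\ip{F_p}{ST}|\le\sum_i|\ip{f_i}{\partial_iS\,\partial_iT}|\le\sum_i[f_i]_i\|\partial_iS\|\|\partial_iT\|\lesssim\eps W,
\]
that is, $[F_p]\lesssim\eps W$. Now let $\deg S\ge1$. The component of $F_p\con S$ in $H$ has norm at most $[F_p]$. Also, $\partial_k^2(F_p\con S)$ is $R_k\con S$ times a factor in $[0,1]$. Hence \eqref{gap} and \eqref{Rb} give $\|F_p\con S\|\lesssim W$.

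Similarly, \eqref{gap} and \eqref{Rb} give $\dist(\partial_i\partial_jF_p,H)\lesssim\eps W$. For unit $T\in H$ of degree $p-2$,
\[
\ip{\partial_i\partial_jF_p}T=p(p-1)\ip{F_p\con T}{\ell_i\ell_j},\qquad \dist(\ell_i\ell_j,H)^2\lesssim\sum_kC_{ik}^2C_{jk}^2\lesssim\eps^2 .
\]
By the two bounds just proved, this inner product is $\lesssim\eps W$ in absolute value. So $\|\partial_i\partial_jF_p\|\lesssim\eps W$. Choosing $\Lambda$ larger than the implicit factors proves \eqref{I1}--\eqref{I3}.
\end{proof}

The next lemma is proved by the Kac--Rice method, which was applied to empirical risk minimization in \cite{MBB,AMS}.

\begin{lemma}\label{planting}
Let $2\le N\le M-2$. Let $f$ be smooth on an open convex set $\mathcal O\subset\R^M$, with positive definite Hessian, compact sublevel sets and a nonzero minimizer. Let $G\in\R^{M\times N}$ be standard Gaussian, and restrict to the event that $\range G$ meets $\mathcal O$. Let $v$ minimize $f$ on $\range G$. Almost surely $v\neq0$ and $\nabla f(v)\ne0$. Put
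\[
\nu=-\nabla f(v)/\|\nabla f(v)\|,\qquad \xi=\sqrt{M-N}\,v/\|v\|-\sqrt N\,\nu .
\]
The following hold with universal implicit constants.
\begin{enumerate}
\item[(i)] The density of $\xi$ with respect to the uniform law on $\sqrt M\,S^{M-1}$ is $O(\sqrt M)$.
\item[(ii)] Let $\mathcal E$ be a Borel set of pairs consisting of a vector and a subspace, and let $G'\in\R^{M\times(N-1)}$ be standard Gaussian. Suppose that for every fixed $v\ne0$ with $0\ne\nabla f(v)\perp v$,
\[
\PP\bigl((v,\ \R v+\range((I-\nu\nu^\intercal)G'))\in\mathcal E\bigr)\le\pi_0 .
\]
Then $\PP((v,\range G)\in\mathcal E)=O(M^{3/2}\sqrt{\pi_0})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Almost surely $G$ is injective, its range misses the minimizer of $f$, and $G^\intercal\nabla f(0)\ne0$ if $0\in\mathcal O$. This gives the first assertion.

Let $\mathcal C$ be the open cone of vectors $p$ such that the minimizer $v(p)$ of $f$ on $\R p$ exists, is a positive multiple of $p$, and has nonzero gradient. The associated unit vector $\nu(p)\perp p$ is smooth and constant on rays. Let $E_p=\{p,\nu\}^\perp$ and $e\in E_p$. Differentiating $\|\nu\|=1$ and $\ip\nu p=0$ shows that $d\nu[e]\in E_p$. Differentiating $\ip{\nabla f(v(p))}p=0$ shows that $dv[e]$ is $\|v\|/\|p\|$ times the vector of $e+\R p$ that is $\nabla^2f$-orthogonal to $p$. So $\Theta=-\|p\|\,d\nu|_{E_p}$ is a positive multiple of a Schur complement of $\nabla^2f|_{\nu^\perp}$, and is symmetric and positive definite. Extend it by zero to $\R^M$.

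On $\{\theta\in S^{N-1}:G\theta\in\mathcal C\}$, consider the tangent field $V(\theta)=G^\intercal\nu(G\theta)$. It vanishes exactly at the point $\theta_*$ with $v(G\theta_*)=v$. Write $p=G\theta$, and let $G_\perp$ be the restriction of $G$ to $\theta^\perp$. The absolute Jacobian of $V$ at its zero is
\[
\mathcal J=\|p\|^{1-N}\det(G_\perp^\intercal\Theta G_\perp)>0 .
\]
Let $\Psi\ge0$ be continuous with compact support in $\{(G,\theta):G\theta\in\mathcal C\}$. Then $\Psi(G,\theta_*)$ is the limit, as $t\to0$, of $\int\Psi\mathcal J1_{\{\|V\|<t\}}\,d\theta$ divided by the volume of the ball of radius $t$ in $\R^{N-1}$. Given $\theta$ and $p$, the vector $V=G_\perp^\intercal\nu$ is standard Gaussian and independent of $(I-\nu\nu^\intercal)G_\perp$. By Fatou's lemma,
\begin{equation}\label{KR}
\E\Psi(G,\theta_*)\le(2\pi)^{(1-N)/2}\int_{S^{N-1}}\E'[\Psi\mathcal J]\,d\theta,
\end{equation}
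where under $\E'$ the vector $p$ is standard Gaussian and $G_\perp=(I-\nu\nu^\intercal)G'$. This inequality between Radon measures extends to all Borel $\Psi\ge0$.

Apply Cauchy--Binet in an eigenbasis of $\Theta$. It writes $\det(G_\perp^\intercal\Theta G_\perp)$ as a nonnegative combination of squared Gaussian determinants of order $N-1$. Each has mean $(N-1)!$ and second moment $(N-1)!\,(N+1)!/2$. So, given $p$, the determinant has mean $(N-1)!\,e_{N-1}(\Theta)$, where $e_{N-1}$ is the elementary symmetric polynomial of the eigenvalues. Its $L^2$ norm is at most $N$ times its mean. Integrating out $\theta$ and $\|p\|$ on the right of \eqref{KR}, we find that the direction of $p$ has density
\[
\frac{2\,\Gamma(\frac{N+1}2)\,\Gamma(\frac{M-N+1}2)}{\Gamma(M/2)}\;e_{N-1}(\Theta)
\]
with respect to the uniform law.

Let $a=\sqrt{1-N/M}$ and $b=\sqrt{N/M}$. The map $p\mapsto ap-b\nu(p)=\xi/\sqrt M$ is injective on unit vectors of $\mathcal C$. Indeed, suppose $p$ and $p'$ have the same image and $f(v(p))\le f(v(p'))$. Convexity gives $\ip{\nu(p')}p\ge0$. Pairing the common image with $p$ then gives $a\le a\ip{p'}p$, so $p=p'$.

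The derivative of this map is $a+b\Theta$ on $E_p$. It sends $\nu$ to the unit vector $a\nu+bp$ plus an element of $E_p$. Its Jacobian is therefore
\[
\det\nolimits_{E_p}(a+b\Theta)\ge a^{M-N-1}b^{N-1}e_{N-1}(\Theta).
\]
Dividing the density by this bound and using Stirling's formula gives (i). In particular, the right side of \eqref{KR} has total mass $O(\sqrt M)$. Cauchy--Schwarz, applied conditionally on $(\theta,p)$, now gives (ii).
\end{proof}

The following proof uses the standard leave-one-out argument for sample covariance matrices \cite{SB}.

\begin{lemma}\label{diagonal}
Fix $c_1>0$. Let $r\le M$ and $q\in[c_1,1/c_1]^M$ satisfy $(\sum_i\sqrt{q_i})^2\ge(M-r+c_1M)\sum_iq_i$. Let $G'\in\R^{M\times r}$ be standard Gaussian, and let $\eps=\sqrt{(\log M)/M}$. With probability $1-O(M^{-10})$, there is $W\succeq0$ such that $G'WG'^\intercal$ has norm $O(1)$ and equals $\diag(q)+O(\eps)$ entrywise. The constants depend only on $c_1$.
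\end{lemma}
\begin{proof}
The hypothesis implies $r\ge c_1M$. Rescale $q$ by a bounded factor so that $\sum_i\sqrt{q_i}=\sum_iq_i$. Then $\sum_i(1-\sqrt{q_i})^2\le r-c_1M$. Let $t=1+\mathrm i\vartheta$, where $\vartheta>0$ is a small constant. Choose real numbers $\lambda_i=q_i^{-1/2}-1+O(\vartheta^2)$ with $|1+t\lambda_i|^2=1/q_i$. For $\im t'>0$, put
\[
\psi_i(t')=\frac{t'\lambda_i}{1+t'\lambda_i},\qquad \zeta(t')=\frac1{t'}\Bigl(\frac1r\sum_i\psi_i(t')-1\Bigr).
\]
Direct computation gives
\begin{equation}\label{stab}
\im\zeta(t')=\frac{\im t'}{|t'|^2}\Bigl(1-\frac1r\sum_i|\psi_i(t')|^2\Bigr),\qquad
\zeta(t')-\zeta(t)=\frac{t'-t}{tt'}\Bigl(1-\frac1r\sum_i\psi_i(t)\psi_i(t')\Bigr).
\end{equation}
For small $\vartheta$ we have $r^{-1}\sum_i|\psi_i(t)|^2\le1-c_1/2$. So $\im\zeta(t)$ is bounded below by a positive constant.

Let $g_i$ be the rows of $G'$. Put $R=(r^{-1}\sum_i\lambda_ig_ig_i^\intercal-\zeta(t))^{-1}$, and let $R_i$ be the same resolvent with the $i$th term removed. These matrices have bounded norm. Let $\hat t=\tr R/r$. The following holds with probability $1-O(M^{-10})$. We have $\|G'\|=O(\sqrt M)$, so $\im\hat t$ and all $|1+\hat t\lambda_i|$ are bounded below. By the Hanson--Wright inequality, Gaussian tail bounds and $\tr(R-R_i)=O(1)$,
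\[
t_i:=g_i^\intercal R_ig_i/r=\hat t+O(\eps),\qquad g_i^\intercal R_ig_j/r=O(\eps)\quad(j\ne i).
\]
The Sherman--Morrison formula gives $g_i^\intercal R=g_i^\intercal R_i/(1+\lambda_it_i)$. Substituting into $\tr(R^{-1}R)=r$ yields $\zeta(\hat t)=\zeta(t)+O(\eps)$. The first identity in \eqref{stab} then shows $r^{-1}\sum_i|\psi_i(\hat t)|^2<1$. The second identity and Cauchy--Schwarz give $\hat t=t+O(\eps)$.

Take $W=\im R/(r\vartheta)\succeq0$. Then $g_i^\intercal Wg_j=O(\eps)$ for $i\ne j$, and
\[
g_i^\intercal Wg_i=\frac1\vartheta\im\frac t{1+t\lambda_i}+O(\eps)=q_i+O(\eps).\qedhere
\]
\end{proof}

\begin{lemma}\label{projection}
Let $G\in\R^{M\times N}$ be standard Gaussian with $N/M\to\eta_1\in(0,1)$, and let $\Pi$ project onto its range. With high probability, $\Pi=(N/M)I+O(\sqrt{(\log M)/M})$ entrywise, and $\Pi\circ\Pi\succeq c_2I$ for a constant $c_2>0$.
\end{lemma}
\begin{proof}
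The first claim follows from concentration of $\|\Pi x\|^2$ for fixed $x$, and polarization. For the second, $\Pi\succeq GG^\intercal/\|G\|^2$, and all rows of $G$ have norm comparable to $\|G\|$. By the Schur product theorem, it suffices to bound from below the matrix of squared inner products of the normalized rows $\hat g_i$. Write it as $(1-1/N)I+\mathbf 1\mathbf 1^\intercal/N+\Xi$, where $\Xi$ has zero diagonal. For distinct $i,j,k$,
\[
\E\Xi_{ij}^4=O(N^{-4}),\qquad \E[\Xi_{ij}\Xi_{jk}\mid\hat g_i,\hat g_k]=\frac{2\,\Xi_{ik}}{N(N+2)} .
\]
Hence $\E\tr\Xi^4=O(M^3N^{-4}+M^4N^{-6})\to0$, and $\|\Xi\|\to0$ in probability.
\end{proof}

\begin{lemma}\label{limit}
Consider a sequence of pairs $(y,v)$ as in the proof of Theorem \ref{main}(b), with $u\perp v$ and $(y,\xi)$ typical. Along a subsequence, $\alpha,\sigma,\kappa$ have positive finite limits. The empirical moments of $(y_i,\xi_i,s_i,u_i,v_i)$ converge to those of scalar variables, where $(y,\xi)$ is as in \eqref{threshold}, $s>0$, and
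\begin{equation}\label{system}
\begin{gathered}
s^2=\alpha y^2+2yv,\qquad u=y(1/s-1),\qquad v=\sigma\xi+\kappa u,\\
\E s=\E s^2=\alpha,\quad \E[y^2/s]=1,\quad \E\xi u=-\eta\sigma/\kappa,\quad \E v^2=\sigma\,\E\xi v=(1-\eta)\sigma^2 .
\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
Write $\E_m$ for empirical averages. Since $y,u,v$ are mutually orthogonal, $\E_ms=\E_ms^2=\alpha\E_my^2$ and $\E_m[y^2/s]=\E_my^2$. In particular, $\E_ms\le1$. Also $1-\E_ms=f(v)/m\le f(0)/m\to1-2/\pi$. So eventually $\alpha\in[1/2,2]$, and $\E_my|v|$ and $\E_my|u|$ are bounded.

Let $\rho=\sigma/\kappa$. The vectors $v/\sigma$ and $u/\rho$ have mean square at most $1$, and their empirical inner products with $\xi$ tend to $1-\eta$ and $-\eta$. Now $|\xi|\le Ly+(|\xi|-Ly)_+$, and the last term is small in mean square when $L$ is large. It follows that $\sigma$ and $\rho$ are bounded. Hence so are $\E_mv^2$ and $\E_mu^2$.

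Suppose $\rho\to0$ along a subsequence. Then $s\to1$ and $v-(1-\alpha y^2)/(2y)\to0$ in empirical probability. This contradicts the bound on $\E_mv^2$, since $\E y^{-2}=\infty$. Suppose instead that $\sigma\to0$. Then $u-(\alpha^{-1/2}-y)\to0$ in empirical probability, so $\E_m\xi u\to0$, and again $\rho\to0$. Thus $(\alpha,\sigma,\kappa)$ stays in a compact subset of $(0,\infty)^3$.

The first line of \eqref{system} determines $s,u,v$ as continuous functions of $y>0$, $\xi$ and the parameters. They are $O(1+y+|\xi|)$. Indeed, $u\ge-y$, and either $v\ge0$, in which case $u\le\alpha^{-1/2}$, or $v<0$, in which case $u\le\rho|\xi|$. So all moments converge along a subsequence, and the identities pass to the limit.
\end{proof}

\begin{lemma}\label{scalar}
If \eqref{system} holds and $\alpha+\eta<1$, then $\E[s(\xi-\mu u)^2]\le\alpha$ for some $\mu\in\R$.
\end{lemma}
\begin{proof}
Let primes denote derivatives in $\xi$, and put $\psi=\kappa y^2/(s^3+\kappa y^2)\in(0,1)$. Implicit differentiation gives
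\[
s'=\frac{\sigma ys^2}{s^3+\kappa y^2},\qquad u'=-\frac\sigma\kappa\psi,\qquad s''=\frac{\sigma^2}\kappa\psi(1-\psi)(3\psi-1)\le\frac{\sigma^2\psi}{3\kappa}.
\]
Let $I_1=\E\xi s'=\E s''$, $I_2=\E[ys']/\sigma$ and $I_3=\E su^2$. Gaussian integration by parts gives $\E\psi=\eta$ and
\[
\E[s(\xi-\mu u)^2]=\alpha+I_1+2\mu\sigma I_2+\mu^2I_3 .
\]
So it suffices to prove $I_1I_3\le\sigma^2I_2^2$.

By Cauchy--Schwarz,
\[
I_3=\operatorname{Cov}(y^2,s)-(1-\alpha)\le\sqrt{2\alpha(1-\alpha)}-(1-\alpha)\le\tfrac{\sqrt3-1}2<0.367 .
\]
H\"older's inequality with three factors gives
\begin{align*}
0.57<(\E y^{4/3})^3&\le I_2\;\E[s^2+\kappa y^2/s]\;\E[y^2/s]=I_2(\alpha+\kappa),\\
0.5<(\E y^{2/3})^3&\le\E[\psi/\kappa]\;\E[s^2+\kappa y^2/s]\;\E s=\eta\alpha(\alpha+\kappa)/\kappa .
\end{align*}
Let $k=\kappa/\alpha$. Since $\eta\alpha\le1/4$, the second line shows $k<1$. If $k\ge1/8$, we use $I_1\le\sigma^2\eta/(3\kappa)$ to get
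\[
\frac{I_1I_3}{\sigma^2I_2^2}\le\frac{0.367}{0.57^2}\cdot\frac{\eta\alpha(1+k)^2}{3k}\le\frac{0.367}{0.57^2}\cdot\frac{81}{96}<1 .
\]

Now let $k<1/8$. For $t>0$, put $c_t=\alpha-2\kappa+2\kappa/t$. Given $y$, we have $s=t$ exactly when $\xi$ equals $\xi_t=(t^2/y-c_ty)/(2\sigma)$. Let $\varphi$ be the standard normal density. Then
\[
\partial_y\varphi(\xi_t)=\xi_t\varphi(\xi_t)\Bigl(\frac{c_t}\sigma+\frac{\xi_t}y\Bigr)\ge\frac{c_t}\sigma\,\xi_t\varphi(\xi_t).
\]
Integration by parts in $y$ gives $\E\,\partial_y\varphi(\xi_t)=\E\,y\varphi(\xi_t)$. Changing variables from $\xi$ to $t$,
\[
I_1=\int_0^\infty\E\,\xi_t\varphi(\xi_t)\,dt\le\frac\sigma{\alpha-2\kappa}\int_0^\infty\E\,y\varphi(\xi_t)\,dt=\frac{\sigma^2I_2}{\alpha-2\kappa}.
\]
Therefore
\[
\frac{I_1I_3}{\sigma^2I_2^2}\le\frac{0.367}{0.57}\cdot\frac{1+k}{1-2k}\le\frac{0.367}{0.57}\cdot\frac32<1 .\qedhere
\]
\end{proof}

\begin{lemma}\label{numbers}
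We have $3.2<\delta_*<3.5$.
\end{lemma}
\begin{proof}
All values below follow from $\E y^a=2^{a/2}\Gamma(\frac{a+1}2)/\sqrt\pi$. Take $w=((1+\sqrt y)/2+0.3\,\xi)^2$. Then $\E\sqrt{yw}\ge0.8100$ and, to four decimals, $\E yw=0.9513$, $\E\xi w=0.5467$ and $\E w^2=1.3338$. Both ratios in \eqref{threshold} exceed $0.689>1-1/3.2$.

For the upper bound, let $\omega$ be the multiple of $y^{-2/3}e^{-0.26\xi}$ with $\E y^2\omega=1$, and let $u=y(\omega-1)$. Then $\E[1/\omega]=\frac23e^{0.0676}<0.714$. Also $\E yu=0$, $\E\xi u<0$ and $(\E\xi u)^2>0.29\,\E u^2$. Normalize any $w$ so that $\E yw=1$ and $\E\xi w\ge0$. If its second ratio is at least $0.71$, then comparing angles with $\xi$ gives $\E uw=\E u(w-y)\le0$. By Cauchy--Schwarz, its first ratio is then at most $\E[1/\omega](1+\E uw)<0.714$. So the supremum is at most $0.714<1-1/3.5$.
\end{proof}

\end{document}
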